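\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\gev}{\mathfrak g_{\bar 0}}
\newcommand{\hgev}{\hat{\mathfrak g}_{\bar 0}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\vac}{|0\rangle}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\ev}{ev}
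\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\tr}{tr}
\newenvironment{stmt}[1]{\textbf{#1.}\ \itshape}{\par\medskip}

\begin{document}
\setcounter{section}{-1}

\title{On simplicity of universal $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all levels at which the universal $W$-algebra of a simple Lie
algebra or a basic Lie superalgebra is simple, for an arbitrary even nilpotent
element. To this end we compute the vacuum determinant of the $W$-algebra.
It follows that the quantum Hamiltonian reduction of a simple affine vertex
algebra is always simple or zero. We also settle the remaining cases of the
length two problem for vacuum modules at non-negative integer levels.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $\fg$ be a simple finite-dimensional Lie algebra over $\CC$, or one of the
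simple Lie superalgebras $\fsl(m,n)$, $\psl(n,n)$, $\osp(m,2n)$, $D(2,1,a)$,
$F(4)$, $G(3)$. Fix a non-degenerate even invariant form $(.|.)$ on $\fg$, and
let $V^k$ be the vacuum module of level $k$ over the affinization $\hat\fg$.
A nilpotent element $f\in\gev$ gives rise to a functor $H$ of quantum
Hamiltonian reduction and to the {\em universal $W$-algebra} \cite{KRW,KW}
$$\cW^k=\cW^k(\fg,f)=H(V^k).$$
For $f=0$ this is $V^k$ itself. The purpose of this paper is to decide, for all
$\fg$, $f$ and $k$, whether the vertex algebra $\cW^k(\fg,f)$ is simple.

\subsection{}\label{known}
Denote by $2h^\vee$ the eigenvalue of the Casimir operator on $\fg$, and for a
non-isotropic root $\alpha$ put
$$\kappa:=k+h^\vee,\qquad \kappa_\alpha:=\frac{2\kappa}{(\alpha|\alpha)}.$$
The case $f=0$ was solved by Gorelik and Kac \cite{GK1} in defect at most one,
and by Hoyt and Reif \cite{HR} in general. For $\kappa\ne0$, the module $V^k$
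is reducible exactly when
\begin{itemize}
\item $\kappa_\alpha\in\QQ_{>0}\setminus\{1,\frac12,\frac13,\dots\}$ for a short
root $\alpha$, if $\fg$ is a Lie algebra;
\item $2\kappa_\alpha\in\QQ_{>0}\setminus\{1,\frac13,\frac15,\dots\}$ for a long
root $\alpha$, if $\fg=\osp(1,2n)$;
\item $\kappa_\alpha\in\QQ_{>0}$ for some even root $\alpha$, in the other cases.
\end{itemize}
For minimal $f$ the answer for Lie algebras is in \cite{GK1}. For superalgebras
it is known in part \cite{GK2}, with several infinite families left open. For
arbitrary $f$, Creutzig and Linshaw \cite{CL} proved simplicity at generic $k$.

\subsection{}
Let $\fg^{(i)}$ be the simple ideals of $\gev$. Denote by $\theta_i$ a long root
of $\fg^{(i)}$, by $f_i$ the component of $f$ in $\fg^{(i)}$, and set
$k_i:=2k/(\theta_i|\theta_i)$. We call $\fg^{(i)}$ {\em positive} if
$\kappa_{\theta_i}\in\QQ_{>0}$.

\subsubsection{}\label{main}
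\begin{stmt}{Theorem}
The vertex algebra $\cW^k(\fg,f)$ is simple if and only if $\kappa\neq0$ and at
least one of the following conditions holds:
\begin{enumerate}
\item[(a)] $V^k$ is irreducible;
\item[(b)] for every positive ideal $\fg^{(i)}$, the number $k_i$ is an integer
and $f_i$ is a principal nilpotent element of $\fg^{(i)}$;
\item[(c)] $\fg=\osp(2m+1,2)$ with $m\ge1$ or $\fg=G(3)$, one has
$\kappa_\delta=2$ for a non-isotropic odd root $\delta$, and the component of
$f$ in $\fso_{2m+1}$ (resp., in $G_2$) is principal.
\end{enumerate}
\end{stmt}

\subsubsection{}
\begin{stmt}{Corollary}
Let $\fg$ be a simple Lie algebra, with long roots of squared length $2$. Then
$\cW^k(\fg,f)$ is simple if and only if either $V^k$ is irreducible, or $f$ is
principal and $k+h^\vee$ is a positive integer.
\end{stmt}

\subsubsection{}
Let $f=f_\theta$ be a minimal nilpotent element in the sense of \cite{KW}, let
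$(\theta|\theta)=2$, and let $k\in\ZZ_{\ge0}$, $\kappa\neq0$. Then $V^k$ is
reducible, and by \cite[Theorem 9.1.2]{GK1} it has length two if and only if
$\cW^k(\fg,f_\theta)$ is simple. Condition (c) never holds for $f_\theta$. We
thus obtain the answer to \cite[Problem 5.3]{HR}, including all the cases listed
as open in \cite{GK2}.

\begin{stmt}{Corollary}
Under these assumptions $V^k$ has length two if and only if $\pm\theta$ are the
only even roots $\alpha$ with $\kappa_\alpha\in\QQ_{>0}$.
\end{stmt}

For instance, the vacuum module over the $N=4$ superconformal algebra is
irreducible for $c=-12$ and $c=-18$.

\subsection{}
Varying the level gives Jantzen filtrations $\cF^iV^k$ and $\cF^i\cW^k$.
Theorem \ref{main} rests on the following comparison, which yields an explicit
formula for the vacuum determinant of $\cW^k$ (see \ref{detW}).

\subsubsection{}\label{jantzen}
\begin{stmt}{Theorem}
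For any $\fg,f,k$ there is an integer $m\geq 0$ such that
$H(\cF^{m+i}V^k)=\cF^i\cW^k$ for all $i\ge0$.
\end{stmt}

The simple graded quotient of $V^k$ is $V_k=V^k/\cF^1V^k$, and $H$ is exact
by \ref{exact}. Hence $H(V_k)$ is zero if $m>0$ and is $\cW^k/\cF^1\cW^k$ if
$m=0$.

\subsubsection{}
\begin{stmt}{Corollary}
For any $\fg,f,k$, the vertex algebra $H(V_k)$ is either zero or the simple
graded quotient of $\cW^k(\fg,f)$.
\end{stmt}

This is the vacuum case of a conjecture going back to \cite{FKW,KRW}; see
\cite{AJM} for a discussion. It was known for minimal $f$ \cite{Ar1}, and for
Lie algebras under various restrictions on $f$ and $k$, see \cite{Ar2,AvE}. We
understand that Dhillon and F\ae rgeman have announced a geometric approach for
Lie algebras; we have not seen it.

\subsection{}
The proof of Theorem \ref{jantzen} follows the plan used in \cite{GK1} for the
Virasoro and Neveu--Schwarz algebras: one bounds the multiplicity of each zero
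of the determinant from below and then compares degrees. (The vacuum
determinant of $W_3$ is found in \cite{BK}.) In Section \ref{secH} we extend
Arakawa's vanishing theorem \cite{Ar3} to superalgebras, by a conjugation of
differentials modelled on \cite{ACF}. In Section \ref{secV} we rewrite the
vacuum determinant of \cite{GK1} as a sum over non-isotropic roots. The degrees
are compared in Section \ref{secW}.

Sections \ref{secsimple} and \ref{secnon} prove the two implications of Theorem
\ref{main}. The ideals in Section \ref{secnon} come from parabolic Wakimoto
realizations \cite{F}, composed with a simple quotient for the Levi subalgebra.
For Lie algebras, such compositions were recently used in \cite{ADS} to study
the associated variety of $V_k$.

\section{Preliminaries}

\subsection{Roots}\label{roots}
Include $f$ in an $\fsl_2$-triple $e,2x,f$, and let
$\fg=\bigoplus_{j\in\frac12\ZZ}\fg_j$ be the grading by $\ad x$. Take a Cartan
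subalgebra $\fh\ni x$. Let $\Delta$ be the set of roots, $Q$ the root lattice,
$s:Q\to\{\pm1\}$ the parity character and $W$ the Weyl group. For $\psl(n,n)$ we
use the roots and the root lattice of $\mathfrak{gl}(n,n)$. Choose $\Delta^+$ so
that $\alpha(x)\ge0$ for $\alpha\in\Delta^+$, and let
$\rho=\frac12\sum_{\alpha\in\Delta^+}s(\alpha)\alpha$. Put
$c_\alpha=(\alpha|\alpha)/2$, and $\mu(\alpha^\vee)=(\mu|\alpha)/c_\alpha$ if
$c_\alpha\neq0$.

We call an even root $\alpha$ {\em ordinary} if $\alpha/2\notin\Delta$. From the
list of root systems one reads off the following. If $\alpha$ is ordinary, then
$\rho(\alpha^\vee)$ and $h^\vee/c_\alpha$ are integers. If $\delta$ is a
non-isotropic odd root, then $2\delta$ is a long root of a symplectic ideal of
$\gev$, all $\beta(\delta^\vee)$ with $\beta\in\Delta$ are even,
$\rho(\delta^\vee)$ is odd, and $h^\vee/c_{2\delta}\in\frac12+\ZZ$.

\subsection{Characters}\label{chars}
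Let $\KL_k$ be the category of $Q\times\ZZ_{\ge0}$-graded $\hat\fg$-modules of
level $k$, the first grading being by $\fh$-weights, and the second one, called
{\em energy}, having finite-dimensional components. For $M\in\KL_k$ put
$\sch M=\sum s(\mu)\dim M_{\mu,n}\,e^\mu q^n$.

Fix a $W$-invariant Euclidean norm on $Q\otimes\mathbb R$. A family of series in
$\CC[Q]((q^{1/2}))$ is {\em quadratic} if there is $c>0$ such that
$|\mu|^2\le c(n+c)$ for all monomials $e^\mu q^n$ occurring in it. Quadratic
series form a ring with the automorphism
$$\sigma(e^\mu q^n)=s(\mu)e^\mu q^{n-\mu(x)}.$$
We extend $\sigma$ to the field of fractions, whose elements we expand as
Laurent series in $q^{1/2}$ with coefficients rational in the $e^\mu$. If the
coefficients of $\sigma(Y)$ are regular at the point where all $e^\mu=1$, we
write $\ev Y$ for the series of their values there.

Let $\Pi=\prod(1-q^le^\alpha)$, where $\alpha\in\Delta\cup\{0\}$, $l\ge0$ and
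$(\alpha,l)\ne(0,0)$. One may apply $\sigma$ termwise to a $q$-adically
convergent sum whose terms form a quadratic family after multiplication by a
fixed power of $\Pi$. Since the subproducts of $\Pi$ form a quadratic family,
this covers the explicit sums \eqref{closed} and \eqref{cut} below.

\subsection{The reduction}\label{red}
We recall what we need from \cite{KRW,KW}. The complex is $C(M)=M\otimes F$,
where $F$ is generated by the ghosts $\varphi_\alpha,\varphi^\alpha$
($\alpha(x)>0$) and the neutral fields $\Phi_\alpha$ ($\alpha(x)=\frac12$). We
give these generators energies $1,0,\frac12$ and {\em charges}
$\alpha(x),-\alpha(x),0$ respectively. The charge on $M$ is the eigenvalue of
$x$, and the {\em conformal weight} is energy minus charge. The differential $d$
is the zero mode of a field. It preserves conformal weight and does not increase
energy. We write $H^n(M)$ for the cohomology, $H=H^0$, and $\ch H(M)$ for the
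generating series of dimensions by conformal weight.

One has $C(V^k)=C_+\otimes C_-$, where $C_+$ is generated by the
$\varphi_\alpha,d\varphi_\alpha$ and has cohomology $\CC$. The subalgebra $C_-$
is freely generated by the $\varphi^\alpha$, the $\Phi_\alpha$ and the currents
$J^a=a+(\text{ghost bilinear})$, $a\in\fg_{\le0}$. All these have positive
conformal weight. Put $\varphi^a=\sum_\alpha(a|e_\alpha)\varphi^\alpha$. Up to
signs,
\begin{equation}\label{dJ}
dJ^a=\varphi^{[f,a]}+k\,\partial\varphi^a+\dots,\qquad d\Phi_b=\varphi^{[f,b]},
\end{equation}
where the dots stand for terms $\partial\varphi^\alpha$, $\varphi^\alpha J^b$,
$\varphi^\alpha\Phi_\beta$ with coefficients independent of $k$, and
$d\varphi^\alpha$ is quadratic in the $\varphi^\beta$. The cohomology of $C_-$
is $\cW^k$, placed in degree zero. It has one free generator of conformal weight
$j_a+1$ for each element $a\in\fg_{-j_a}$ of a homogeneous basis of the
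centralizer $\fg^f$. All this remains true if $k$ is an indeterminate.

\subsubsection{}\label{weyl}
For $\xi\in\gev$ the rule $at^{-n}\mapsto\delta_{n,1}(\xi|a)$ defines a
character of $U(t^{-1}\fg[t^{-1}])$. Let $\fm_\xi$ be its kernel. Our sign
convention for $d$ is that it imposes the constraints $e_\alpha(z)=(f|e_\alpha)$
for $\alpha(x)\geq1$.

\begin{stmt}{Lemma}
{\rm(i)} If $V(E)$ is induced from a finite-dimensional graded $\fg[t]$-module
$E$, then $\ch H(V(E))=\ch\cW^k\cdot\ev\sch E$.

{\rm(ii)} If $M\in\KL_k$ and $M\ne\fm_fM$, then $H(M)\neq0$.
\end{stmt}
\begin{proof}
We repeat the argument of \cite[\S4]{KW}. The complex $C(V(E))$ is
quasi-isomorphic to its subcomplex $C_-\otimes E$, whose conformal weight spaces
are finite-dimensional. Filter it by charge, now counting each $\Phi_\alpha$ as
$\frac12$. The part of $d$ which lowers the charge is
$J^a\mapsto\varphi^{[f,a]}$, $\Phi_b\mapsto\varphi^{[f,b]}$. Its cohomology is
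the tensor product of $E$ and the free differential superalgebra on $\fg^f$, in
degree zero. This proves (i), and shows that each homogeneous $v\in E$ becomes a
cocycle after adding terms of higher charge.

Taking the vacuum coefficient in $F$ gives a morphism of complexes
$C(M)\to M/\fm_fM$. For $M=V(E)$ the target is $E$, and the above cocycle goes
to $v$ plus vectors of higher charge. So $H(M)\to M/\fm_fM$ is onto for
$M=V(E)$. It is then onto for any $M$, since $M$ is a sum of quotients of such
modules.
\end{proof}

The lemma and its proof are equally valid for $\gev$ in place of $\fg$.

\subsection{The invariant form}
The Virasoro mode $L_1$ acts on $C_-$ polynomially in $k$, and kills the
conformal weight one component of $\cW^k$. Hence $\cW^k$ has an invariant
bilinear form, see \cite{Li,KMP}. For $u,v$ of conformal weight $N$ it is given,
up to a root of unity, by
\begin{equation}\label{form}
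(u,v)\vac=\sum_{j\ge0}\frac1{j!}(L_1^ju)_{(2N-1-j)}v .
\end{equation}
Let $\det_N\in\CC[k]$ be its determinant in conformal weight $N$. The radical
$\cF^1\cW^k$ is the maximal proper graded ideal, and for $\kappa\ne0$ all ideals
are graded. Set
$$\nu_\pm(n)=\frac{q^n}{1\mp q^n},\qquad
\Sigma(q)=\sum_a(2j_a+1)\sum_{n\in j_a+\ZZ_{>0}}\nu_{s(a)}(n),$$
where $a$ runs through the basis of $\fg^f$ and $s(a)=\pm$ is its parity.

\subsubsection{}\label{degree}
\begin{stmt}{Proposition}
One has $\det_N\ne0$ and, coefficientwise,
$\sum_N(\deg\det_N)q^N\le\ch\cW^k\cdot\Sigma(q)$.
\end{stmt}
\begin{proof}
We use a version of the free field limit of \cite{CL}. Assign order $1$ to $k$,
order $j+\frac12$ to $J^a$ with $a\in\fg_{-j}$, order $\alpha(x)-\frac12$ to
$\varphi^\alpha$, and order $0$ to $\Phi_\alpha$ and $\partial$. The resulting
increasing filtration of $C_-$ is compatible with $d$ and with all products. In
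the associated graded algebra the only surviving brackets are those of the
$\Phi_\alpha$ and $[J^a{}_\lambda J^b]=k\lambda(a|b)$ for $a,b\in\fg_0$. The
differential reduces to the linear terms displayed in \eqref{dJ}.

Since $\ad f:\fg_j\to\fg_{j-1}$ is onto for $j\le\frac12$, this linear map is
onto the $\CC[k,\partial]$-span of the $\varphi^\alpha$. Its kernel on the span
of the $J^a,\Phi_\alpha$ has the basis
$$w^a=J^a\pm k\,\partial J^{a_1}\pm k^2\partial^2J^{a_2}\pm\cdots,\qquad
a=a_0\in\fg^f\cap\fg_{-j}.$$
Here $a_i\in\CC(\ad e)^ia$ and $[f,a_i]=a_{i-1}$. The last term is
$(k\partial)^jJ^{a_j}$ if $j\in\ZZ$, and $(k\partial)^{j+1/2}\Phi_{a_{j+1/2}}$
otherwise. Thus the generators of $\cW^k$ can be chosen of order $j_a+\frac12$,
with symbols $w^a$. The brackets of the $w^a$ are scalar and pair them
non-degenerately. So every non-zero graded ideal meets $\CC[k]\vac$, and
$\det_N\ne0$.

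The commutator $[L_1,J^a_{(n)}]$ is a multiple of $J^a_{(n+1)}$ plus, for
$n=-1$, a scalar $-2k(x|a)+\mathrm{const}$. Hence $L_1$ raises the order by at
most $\frac12$. The corresponding map on symbols is the derivation which sends
$J^a$ to $-2k(x|a)$ and kills the $\Phi_\alpha$ and all derivatives of the
generators. As $(x|\fg^f)=0$, it kills all $\partial^nw^a$. Therefore $L_1$ does
not raise the order on $\cW^k$. By \eqref{form}, $\deg\det_N$ is at most twice
the sum of the orders of the PBW monomials of conformal weight $N$. This is the
stated bound.
\end{proof}

\section{Exactness and characters}\label{secH}

\subsection{}\label{exact}
\begin{stmt}{Theorem}
{\rm(i)} One has $H^n(M)=0$ for $n\ne0$ and $M\in\KL_k$. In particular, $H$ is
exact on $\KL_k$.

{\rm(ii)} If $M$ is a subquotient of $V^k$, then
$\ch H(M)=\ch\cW^k\cdot\ev(\sch M/\sch V^k)$. For $k$ in a bounded set, all the
series $\Pi\cdot\sch M/\sch V^k$ together form a quadratic family.
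\end{stmt}

For a simple Lie algebra and any $k$, assertion (i) is Arakawa's theorem
\cite[\S4]{Ar3}. It extends to direct limits of modules. It also implies that,
for a complex $K$ of such modules, the total complex of $C(K)$ has cohomology
$H(H^\bullet(K))$: this is clear for bounded $K$, and any $K$ is a direct limit
of bounded subcomplexes. Taking the simple ideals one at a time, we get (i) for
the reduction $H_{\bar0}$ attached to the pair $(\gev,f)$.

Let $F'\subset F$ be generated by the odd $\Phi_\alpha$. We construct below a
vertex algebra $\cA$ of free fermions and an isomorphism
\begin{equation}\label{compare}
H^n(M)\otimes\cA\cong H^n_{\bar0}(M)\otimes F'
\end{equation}
which preserves conformal weight. This proves (i).

\subsection{Proof of \eqref{compare}}
\subsubsection{}\label{shapiro}
Let $N$ be the unipotent supergroup of $\fn=\fg_{>0}$. The space $N/N_{\bar0}$
has homogeneous coordinates $\gamma^\beta$, indexed by the odd roots of $\fn$.
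An element $a\in\fn$ acts by a vector field
$\sum P_a^\beta(\gamma)\partial/\partial\gamma^\beta$, whose value at the origin
is $a\bmod\fn_{\bar0}$. Let $\cA$ be generated by conjugate free fields
$b_\beta,\gamma^\beta$, of energies $1,0$ and charges $\beta(x),-\beta(x)$. Put
$a^\cA=\sum P_a^\beta(\gamma)b_\beta$. The polynomial $P^\beta_a$ involves only
$\gamma^{\beta'}$ with $\beta'(x)<\beta(x)$, so no double contractions occur and
the $a^\cA$ are $\fn$-currents of level zero. Adding them to the currents on $M$
gives a differential $d+Z_{(0)}$ on $C(M)\otimes\cA$, where
$Z=\sum_\alpha\pm e_\alpha^\cA\varphi^\alpha$.

Grade this complex by the number of $b$'s minus the number of $\gamma$'s. The
top component of the differential is $(\sum\pm b_\beta\varphi^\beta)_{(0)}$, of
degree $1$. It is a Koszul differential, whose cohomology on the algebra
generated by $b_\beta,\gamma^\beta,\varphi_\beta,\varphi^\beta$ ($\beta$ odd) is
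$\CC$. So the first page of the spectral sequence lies in degree $0$ for this
grading. With its induced differential it is the complex defining
$H_{\bar0}(M)$, tensored with $F'$, and there are no further differentials. The
spectral sequence converges on each subcomplex of fixed conformal weight and
bounded energy, since these are finite-dimensional. In the limit we find that
$d+Z_{(0)}$ has cohomology $H^\bullet_{\bar0}(M)\otimes F'$.

\subsubsection{}
It remains to show that $d+Z_{(0)}$ is conjugate to $d$. As $\cA$ is fermionic,
its conformal weights are bounded below and have finite multiplicities. Let
$\cA^+$ be its part of positive charge, and let $U_n$ be the conformal weight
$n$ component of $C_-\otimes\cA^+$. With the differential $d$ and the
$(0)$-th product, $\mathfrak k=U_1/\partial U_0$ is a finite-dimensional
nilpotent differential graded Lie superalgebra, and $Z$ is a Maurer--Cartan
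element of it. The map $\partial$ is injective on $U_0$, and $C_-$ has
cohomology only in degree zero. Hence $H^1(\mathfrak k)=0$, and $Z$ is gauge
equivalent to zero. That is, for some even $Y\in U_1$ of ghost number zero,
$$e^{\ad Y_{(0)}}(d)=d+Z_{(0)}.$$

The operator $Y_{(0)}$ strictly raises the charge $j$ of the factor $\cA$. Since
charges in $C_-$ are non-positive, it does not increase the difference between
the total energy and $j$. This difference is at least the conformal weight of
the factor $\cA$, which tends to infinity with $j$. So $Y_{(0)}$ is locally
nilpotent on $C(M)\otimes\cA$, and $e^{Y_{(0)}}$ is the required
conjugation.\qed

\subsection{Proof of Theorem \ref{exact} (ii)}
Let $\rho_0$ be the Weyl vector of $\gev$. Let $\mathcal K_c$ be the class of
graded $\hgev$-modules all of whose simple subquotients have highest weight
$\mu$ and lowest energy $n$ with $|\mu+\rho_0|^2\le c(n+1)$. By the Casimir
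operators of the simple ideals, a subquotient of highest weight $\mu'$ at depth
$n$ in a Weyl module of highest weight $\mu$ satisfies
$|\mu'+\rho_0|^2\le|\mu+\rho_0|^2+cn$, once $c$ is large compared with $|k|$. So
$\mathcal K_c$ contains the Weyl covers of its simple objects. The
$\hgev$-module $V^k$ is filtered by Weyl modules whose tops make up the exterior
algebra of $t^{-1}\fg_{\bar1}[t^{-1}]$, where $|\mu|^2=O(n)$. Thus
$V^k\in\mathcal K_c$ for large $c$.

Let $V_{\bar0}$ be the vacuum module over $\hgev$. We claim that for
$M\in\mathcal K_c$ the series $\sch M/\sch V_{\bar0}$ form a quadratic family,
and that
\begin{equation}\label{evenchar}
\ch H_{\bar0}(M)=\ch H_{\bar0}(V_{\bar0})\cdot\ev(\sch M/\sch V_{\bar0}).
\end{equation}
For Weyl modules this is Lemma \ref{weyl} (i). If $M$ starts in energy $n$, the
kernel and cokernel of $V(M_n)\to M$ lie in $\mathcal K_c$ and start in higher
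energy. Iterating gives the first claim. Moreover, $M$ is a union of modules
finitely filtered by quotients of Weyl modules from $\mathcal K_c$. By
exactness, both sides of \eqref{evenchar} are therefore divisible by
$q^{n-O(\sqrt n)}$, and the iteration proves \eqref{evenchar}.

Now divide \eqref{evenchar} by the same formula for $V^k$ and use
\eqref{compare}. The division commutes with $\ev$, because the lowest
coefficient of
$$\sigma(\sch V^k/\sch V_{\bar0})=\prod_{\beta\text{ odd},\ l\geq1}
(1+q^{l-\beta(x)}e^\beta)$$
does not vanish at $e^\mu=1$.\qed

\section{The vacuum determinant of $V^k$}\label{secV}

\subsection{}
Put
$$\Psi_\kappa=\sum_{i\ge1}\frac{\sch\cF^iV^k}{\sch V^k},\qquad
D=e^\rho\prod_{\beta\in\Delta^+}(1-e^{-\beta})^{s(\beta)},\qquad
\psi_r=\dim\fh+\sum_{\alpha\in\Delta}s(\alpha)e^{r\alpha}.$$
The determinant formula of \cite[\S\S2--3]{GK1} combines two facts. The leading
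term of the determinant, together with the Jantzen sum formula, gives
\begin{equation}\label{total}
\sum_{\kappa\in\CC}\Psi_\kappa=\sum_{r,l\ge1}q^{rl}\psi_r .
\end{equation}
The Casimir operator shows that $D\Psi_\kappa$ contains only monomials
$e^\lambda q^n$ with $(\lambda|\lambda)-(\rho|\rho)=2\kappa n$.

For $\alpha\in\Delta$ introduce
$$A_\alpha(z)=z^{(\rho|\alpha)}\prod_{\beta\in\Delta^+}
\Bigl(\frac{1-z^{-(\beta|\alpha)}e^{-\beta}}{1-e^{-\beta}}\Bigr)^{s(\beta)}.$$
Thus $DA_\alpha(z)$ is obtained from $D$ by the substitution
$e^\lambda\mapsto z^{(\lambda|\alpha)}e^\lambda$. The function $A_\alpha$ is
unchanged if any roots of $\Delta^+$ are replaced by their negatives, both in
the product and in $\rho$. All exponents $\lambda$ in $D$ satisfy
$(\lambda|\lambda)=(\rho|\rho)$, so the two facts give
\begin{equation}\label{Gr}
\Psi_\kappa=\sum_{r,l\ge1}q^{rl}\,[z^{\kappa l}]G_r(z),\qquad
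G_r(z)=\dim\fh+\sum_{\alpha\in\Delta}s(\alpha)e^{r\alpha}z^{rc_\alpha}A_\alpha(z),
\end{equation}
where $[z^j]$ denotes the coefficient of $z^j$. Here $[z^j]G_r$ is the component
of $\psi_r$ with Casimir eigenvalue $2rj$. Being an Adams operation applied to
$\fg$, $\psi_r$ is a finite combination of supercharacters of
finite-dimensional modules. Hence $G_r$ is a {\em finite} sum of powers of $z$.
We may therefore compute its coefficients by expanding all the $A_\alpha$ in any
common direction.

\subsection{}
For non-isotropic $\alpha$ define $B_\alpha$ by
$B_\alpha(z^{c_\alpha})=A_\alpha(z)$. Its expansion at $y=\infty$ is
$B_\alpha(y)=\sum b_{\alpha,j}y^j$, with $j\in\rho(\alpha^\vee)+\ZZ$ bounded
above. One has $wB_\alpha=B_{w\alpha}$ and $B_{-\alpha}(y)=B_\alpha(y^{-1})$. If
$\alpha$ is ordinary or odd, the reflection $s_\alpha$ multiplies $D$ by
$-s(\alpha)$. For such $\alpha$, and for a non-isotropic odd root $\delta$, we get
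\begin{equation}\label{refl}
B_\alpha(ye^{-\alpha})=-s(\alpha)B_\alpha(y^{-1}),\qquad
B_{2\delta}(y^2)=B_\delta(y)=-B_\delta(-y).
\end{equation}
In sums over $\alpha$ and $l$ we abbreviate $u=q^le^\alpha$.

\subsubsection{}\label{sumformula}
\begin{stmt}{Proposition}
For $\kappa\ne0$ one has
\begin{equation}\label{closed}
\Psi_\kappa=\Xi_\kappa+\sum_{\alpha:\ \kappa_\alpha\in\QQ_{>0}}s(\alpha)
\sum_{\substack{l\ge1\\ \kappa_\alpha l\in\rho(\alpha^\vee)+\ZZ}}
u^{\kappa_\alpha l}B_\alpha(u^{-1}),
\end{equation}
where $\Xi_\kappa\in\CC[Q]^W$ does not depend on $q$. Moreover, $\Xi_\kappa=0$
if $\kappa_\alpha>\deg B_\alpha$ for every $\alpha$ in the sum.
\end{stmt}
\begin{proof}
Choose an $\mathbb R$-linear map $\ell:\CC\to\mathbb R$ with $\ell(\kappa)>0$
which kills no non-zero $(\alpha|\beta)$. Expand \eqref{Gr} in powers $z^j$ with
$\ell(j)\to-\infty$.

Let $\alpha$ be isotropic. The leading exponent of $A_\alpha$ is
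$\frac12\sum s(\beta)(\beta|\alpha)$, summed over the $\beta\in\Delta$ with
$\ell((\beta|\alpha))>0$. It is zero, since each eigenspace of
$[e_\alpha,e_{-\alpha}]$ in $\fg$ with non-zero eigenvalue has superdimension
zero. So $\alpha$ contributes nothing to $[z^{\kappa l}]$.

Next let $\ell(c_\alpha)<0$, and put $y=z^{-c_\alpha}$, $\alpha'=-\alpha$. The
term of $\alpha$ in $G_r$ is $\pm e^{-r\alpha'}y^{-r}B_{\alpha'}(y)$, expanded
at $y=\infty$. By Lemma \ref{A1} of the Appendix, its sum over the $W$-orbit
contains no positive power of $y$. So these roots contribute nothing either.

Finally, a root with $\ell(c_\alpha)>0$ contributes
$s(\alpha)\sum_{r,l\ge1}u^rb_{\alpha,\kappa_\alpha l-r}$. Letting $r$ run over
all of $\ZZ$ gives the sum in \eqref{closed}. By Lemma \ref{A1} again, the added
terms with $r<0$ cancel on each orbit. There are finitely many terms with $r=0$,
and none if $\kappa_\alpha>\deg B_\alpha$. Their sum is $W$-invariant and its
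denominator divides the Weyl denominator of $\gev$, so it lies in $\CC[Q]$.
\end{proof}

\section{The vacuum determinant of $\cW^k(\fg,f)$}\label{secW}
In this section we prove Theorem \ref{jantzen} together with the following
formula. We write $Y_{>0}$ for the part of a series $Y$ of positive degree in
$q$, and $\mult_k$ for the order of vanishing at $k$.

\subsection{}\label{detW}
\begin{stmt}{Theorem}
For every $k\in\CC$, the series $\ev\Psi_\kappa$ has no negative powers of $q$, and
$$\sum_N\mult_k({\det}_N)\,q^N=\ch\cW^k\cdot(\ev\Psi_\kappa)_{>0}.$$
In particular, for $\kappa\ne0$ the algebra $\cW^k$ is simple if and only if
$\ev\Psi_\kappa$ is constant.
\end{stmt}

\subsection{Lower bound}
By Theorem \ref{exact}, the $H(\cF^iV^k)$ form a decreasing chain of submodules
of $\cW^k$, and
$$\sum_{i\ge1}\ch H(\cF^iV^k)=\ch\cW^k\cdot\ev\Psi_\kappa.$$
So $\ev\Psi_\kappa$ is a power series. Its constant term $m$ is the number of
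$i\ge1$ with $H(\cF^iV^k)=\cW^k$.

\subsubsection{}\label{incl}
\begin{stmt}{Lemma}
One has $H(\cF^{m+i}V^k)\subset\cF^i\cW^k$ for $i\ge0$.
\end{stmt}
\begin{proof}
Let $\tilde V,\tilde\cW$ be the vacuum module and the $W$-algebra of level
$k+\epsilon$ over $\CC[[\epsilon]]$. Let $\tilde V^n$ consist of the vectors
whose Shapovalov pairing with $\tilde V$ is divisible by $\epsilon^n$. By
definition, $\cF^nV^k=\tilde V^n/\epsilon\tilde V^{n-1}$, and $\cF^n\cW^k$ is
defined in the same way from \eqref{form}.

The module $\tilde V/\tilde V^n$ has a filtration with quotients
$V^k/\cF^jV^k$, $1\le j\le n$, so its cohomology lies in degree zero. Hence
$H(\tilde V^n)\subset\tilde\cW$, and $H^1(\tilde V^n)$ is killed by
$\epsilon^n$. On the other hand, $\epsilon$ acts on $H^1(\tilde V^n)$
surjectively, because $\tilde V^n/\epsilon\tilde V^n\in\KL_k$. Thus
$H^1(\tilde V^n)=0$ for all $n$. It follows that $H(\tilde V^n)$ maps onto
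$H(\cF^nV^k)$ and that $\tilde\cW/H(\tilde V^n)=H(\tilde V/\tilde V^n)$.

For $n=m+i$ the last module has length $i$ in conformal weight zero. So the
conformal weight zero component of the $\tilde\cW$-module $H(\tilde V^{n})$ is
$\epsilon^i\CC[[\epsilon]]\vac$. By \eqref{form}, the pairing of $\tilde\cW$
with $H(\tilde V^n)$ is divisible by $\epsilon^i$.
\end{proof}

\subsubsection{}
The Jantzen sum formula for $\cW^k$ now gives
\begin{equation}\label{lower}
\sum_N\mult_k({\det}_N)q^N=\sum_{i\ge1}\ch\cF^i\cW^k\ \ge\
\ch\cW^k\cdot(\ev\Psi_\kappa)_{>0}\ \geq\ 0 .
\end{equation}
In particular, each coefficient of $(\ev\Psi_\kappa)_{>0}$ vanishes for all but
finitely many $\kappa$. We shall show that
\begin{equation}\label{count}
\sum_{\kappa\in\CC}(\ev\Psi_\kappa)_{>0}=\Sigma(q).
\end{equation}
By Proposition \ref{degree}, this forces the first inequality in \eqref{lower}
to be an equality for every $k$. The inclusions of Lemma \ref{incl} are then
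equalities too, and both theorems follow.

\subsection{Proof of \eqref{count}}
One cannot apply $\ev$ to \eqref{total} directly, since that series is not
quadratic. We first cut off the large levels.

\subsubsection{}
For the non-isotropic roots choose positive integers $n_\alpha$ such that
$n_\alpha c_\alpha=n_\beta c_\beta$ whenever $c_\alpha/c_\beta\in\QQ_{>0}$. For
a large even integer $P$, let $\Omega_P$ be the set of $\kappa$ such that some
$\kappa_\alpha$ is rational and greater than $Pn_\alpha$. Sum \eqref{closed}
over $\Omega_P$. For fixed $\alpha,l$ this is a geometric series. Subtracting
the result from \eqref{total}, we get
\begin{equation}\label{cut}
\begin{split}
\sum_{\kappa\notin\Omega_P}\Psi_\kappa={}&
\sum_{l\ge1}\Bigl(\frac{q^l\dim\fh}{1-q^l}+
\sum_{\alpha\in\Delta}\frac{s(\alpha)u}{1-u}\Bigr)\\
&-\sum_{l\ge1}\sum_{c_\alpha\ne0}
s(\alpha)\frac{u^{Pn_\alpha l+\eta_\alpha}}{1-u}B_\alpha(u^{-1}),
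\end{split}
\end{equation}
where $\eta_\alpha\in\{\frac12,1\}$ is congruent to $\rho(\alpha^\vee)$ modulo
$\ZZ$.

By \eqref{closed}, the $\kappa\notin\Omega_P$ with $\Psi_\kappa\neq0$ form a
bounded set. So, by Theorem \ref{exact} (ii), we may apply $\sigma$ termwise to
both sides. Then put $e^\mu=e^{\tau\mu(h)}$ for a generic
$h\in\mathrm{Hom}(Q,\CC)$, and take the coefficient of $\tau^0$ in each
coefficient of the $q$-series. The left side becomes
$\sum_{\kappa\notin\Omega_P}\ev\Psi_\kappa$. We compute the right side modulo
terms independent of $q$.

\subsubsection{The first sum}
A pair $(\alpha,l)$ gives $\nu_{s(\alpha)}(l-\alpha(x))$ if $l\ne\alpha(x)$, and
a constant otherwise. Decompose $\fg$ under the $\fsl_2$-triple. A summand of
dimension $2j+1$ and parity $s$ gives
$$(2j+1)\sum_{n>j}\nu_s(n)+\sum_{0<n\le j}\bigl((j+n)\nu_s(n)+(j-n)\nu_s(-n)\bigr),
\qquad n\in j+\ZZ.$$
Since $\nu_s(n)+\nu_s(-n)$ is constant, the first sum equals
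\begin{equation}\label{first}
\Sigma(q)+\sum_{\beta(x)>0}2\beta(x)\,\nu_{s(\beta)}(\beta(x)).
\end{equation}

\subsubsection{The second sum}
The terms with $l>\alpha(x)$ have order at least $Pl/2-O(l)$ in $q$, so their
sum tends to zero as $P\to\infty$.

Let $l=\alpha(x)$. Then $u$ becomes $s(\alpha)e^{\tau\alpha(h)}$, and
$u^{\rho(\alpha^\vee)}B_\alpha(u^{-1})$ becomes
$$\prod_{\beta\in\Delta^+}\Bigl(
\frac{1-s(\beta)q^{\beta(x)}e^{-\tau\beta(s_\alpha h)}}
{1-s(\beta)q^{\beta(x)}e^{-\tau\beta(h)}}\Bigr)^{s(\beta)}.$$
Let $\pi_0$ be the product of the even positive roots vanishing at $x$. The
factors with $\beta(x)=0$ do not involve $q$, and their product is
$m_\alpha+O(\tau)$, where $m_\alpha=\pi_0(s_\alpha h)/\pi_0(h)$. The product of
the other factors is
$$1-\tau\alpha(h)\sum_{\beta(x)>0}\beta(\alpha^\vee)\nu_{s(\beta)}(\beta(x))+O(\tau^2).$$
For odd $\alpha$ the factor $(1-u)^{-1}$ is regular at $\tau=0$, and we get a
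constant. For even $\alpha$ it is $-1/(\tau\alpha(h))+O(1)$. So the terms with
$l=\alpha(x)$ add up to
\begin{equation}\label{second}
\sum_{\substack{\alpha\text{ even}\\ \alpha(x)\in\ZZ_{>0}}}m_\alpha
\sum_{\beta(x)>0}\beta(\alpha^\vee)\nu_{s(\beta)}(\beta(x))
=\sum_{\beta(x)>0}2\beta(x)\,\nu_{s(\beta)}(\beta(x)).
\end{equation}
The equality is Lemma \ref{A2}, applied to the derived algebra of
$\gev\cap\bigoplus_{j\in\ZZ}\fg_j$, with $\omega$ the sum of the roots $\beta$
having given values of $\beta(x)$ and $s(\beta)$.

There remain the finitely many terms with $l<\alpha(x)$. Their sum has the form
$\sum_{\lambda>0}q^{-\lambda P}Y_\lambda(P)$, a finite sum in which each
$Y_\lambda$ is a polynomial over $\CC((q^{1/2}))$. If some $Y_\lambda$ were
non-zero, the order of this sum in $q$ would tend to $-\infty$ with $P$. But all
the other parts of \eqref{cut} have given power series. So this sum is zero.

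Subtracting \eqref{second} from \eqref{first} and letting $P\to\infty$, we
obtain \eqref{count}.\qed

\section{The simple cases}\label{secsimple}
Let $\kappa\ne0$. We show that each of the conditions (a), (b), (c) makes
$\ev\Psi_\kappa$ constant. In case (a) one has $\Psi_\kappa=0$.

\subsection{}
The summand in \eqref{closed} is invariant under
$(\alpha,l)\mapsto(-\alpha,-l)$, and is constant for $l=0$ by \eqref{refl}. So,
up to a constant, $\Psi_\kappa=\Xi_\kappa+\sum T_\alpha$, summed over
$\alpha\in\Delta^+$ with $\kappa_\alpha\in\QQ_{>0}$, where
$$T_\alpha=s(\alpha)\sum_{l\in\ZZ,\ \kappa_\alpha l\in\rho(\alpha^\vee)+\ZZ}
u^{\kappa_\alpha l}B_\alpha(u^{-1}).$$
It suffices to show that $\ev\sum T_\alpha=0$. Indeed, $x$ is $W$-conjugate to
$-x$, so the Laurent polynomial $\ev\Xi_\kappa$ is invariant under
$q\mapsto q^{-1}$. If it is also a power series, it is constant.

\subsection{Case (b)}
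The even roots not orthogonal to $\alpha$ belong to a positive ideal, so they do
not vanish at $x$. Hence we may apply $\ev$ to each term of $T_\alpha$. Put
$a=\alpha(x)$, and let $\bar B_\alpha(y)$ be the result of substituting
$e^\mu=s(\mu)q^{-\mu(x)}$ in $B_\alpha(y)$.

If $\alpha$ is ordinary, then $a\in\ZZ$, and $\kappa_\alpha\in\ZZ$ by
\ref{roots}. By \eqref{refl},
$$\ev T_\alpha=-\sum_{l\in\ZZ}q^{\kappa_\alpha l(l-a)}\bar B_\alpha(q^l),\qquad
\bar B_\alpha(q^{a-l})=-\bar B_\alpha(q^l).$$
The terms $l$ and $a-l$ cancel.

If $\alpha=\delta$ is odd, then $\kappa_{2\delta}\in\frac12+\ZZ$, so
$\kappa_\delta\in2+4\ZZ$. In $T_{2\delta}$ the index $l$ is odd. Writing it as
$2n$ and using \eqref{refl}, we obtain
\begin{equation}\label{Tdelta}
T_\delta+T_{2\delta}=-\sum_{n\in\frac12\ZZ}(-1)^{2n}(q^ne^\delta)^{\kappa_\delta n}B_\delta(q^n).
\end{equation}
Under $\ev$ this becomes $-\sum_nq^{\kappa_\delta n(n-a)}\bar B_\delta(q^n)$.
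Again $\bar B_\delta(q^{a-n})=-\bar B_\delta(q^n)$, and the terms $n$ and $a-n$
cancel.

\subsection{Case (c)}
Here $\fsp_2$, with roots $\pm2\delta$, is the only positive ideal, and its
level is an integer. By case (b) we may assume that $f$ has zero component in
it, so that $\delta(x)=0$. The isotropic roots are $\pm\delta\pm\varepsilon_i$,
$1\le i\le m$, where $m=3$ for $G(3)$. The numbers $|\varepsilon_i(x)|$ are
$1,2,\dots,m$. One has
$$B_\delta(y)=\frac{ye^\delta+y^{-1}}{e^\delta+1}\prod_{i=1}^m
\frac{e^\delta+e^{-\delta}-e^{\varepsilon_i}-e^{-\varepsilon_i}}
{y^2e^\delta+y^{-2}e^{-\delta}-e^{\varepsilon_i}-e^{-\varepsilon_i}}.$$
Apply $\sigma$ to \eqref{Tdelta}, set $e^{\varepsilon_i}=1$, and keep
$w=e^\delta$ as a variable. Up to a factor we get
$$\sum_{j\in\ZZ}\frac{g_j\,(Y_j-1)}{\prod_{b=1}^m(Y_j+Y_j^{-1}+q^b+q^{-b})},\qquad
Y_j=q^jw,\quad g_j=q^{j(j-1)/2}w^j .$$
By partial fractions in $Y_j+Y_j^{-1}$, it is enough to show that this sum
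vanishes when the product is replaced by a single factor. Since
$g_{j+1}=g_jY_j$, that sum is
$$\frac{q^bU_b-U_{-b}}{1-q^b},\qquad\text{where }
U_b=\sum_{j\in\ZZ}\frac{g_{j+1}}{1+q^bY_j}.$$
A shift of $j$ gives $U_b+q^{b-1}U_{b-1}=\sum_jg_j$ for all $b\in\ZZ$. The
sequence $q^{-b}U_{-b}$ satisfies the same recursion and agrees with $U_b$ at
$b=0$. Hence $q^bU_b=U_{-b}$, as required.\qed

\section{The non-simple cases}\label{secnon}

\subsection{}\label{crit}
For a graded ideal $I\subset V^k$ put
$X(I)=\{\xi\in\gev\mid I\subset\fm_\xi V^k\}$. This is the associated variety of
$V^k/I$. It is closed and invariant under the adjoint group of $\gev$.

\begin{stmt}{Lemma}
If $I\ne0$ and $f\in X(I)$, then $\cW^k(\fg,f)$ is not simple.
\end{stmt}
\begin{proof}
An automorphism of $U(t^{-1}\fg[t^{-1}])$ takes $\fm_f$ to the augmentation
ideal, so $\bigcap_n\fm_f^nV^k=0$. Hence $I\ne\fm_fI$. By Lemma \ref{weyl} (ii),
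both $H(I)$ and $H(V^k/I)$ are non-zero. By exactness, $H(I)$ is a non-zero
proper ideal.
\end{proof}

For $\kappa=0$ the Sugawara vector is central. It generates an ideal $I$ for
which $X(I)$ is the quadric $(\xi|\xi)=0$. So $\cW^k$ is not simple in this
case, and from now on $\kappa\neq0$.

\subsection{Ideals induced from Levi subalgebras}
The roots lying in a given subspace of $Q\otimes\QQ$ are the roots of the degree
zero part $\fl$ of a $\ZZ$-grading $\fg=\fu_-\oplus\fl\oplus\fu$. Suppose that
$\fl$ is the direct sum of its center and a simple Lie superalgebra $\fs$. We
call $\fs$ a {\em Levi factor}. Let $V^{k'}(\fs)$ be its vacuum module with the
same $\kappa$, for the restricted form, and let $I'$ be the maximal ideal of
$V^{k'}(\fs)$.

\subsubsection{}\label{levi}
\begin{stmt}{Proposition}
If $I'\ne0$, then $V^k$ has a non-zero graded ideal $I$ with
$X(I)\supset X(I')+(\fu_-)_{\bar0}$.
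\end{stmt}
\begin{proof}
We first derive the parabolic Wakimoto realization in the super case. Repeat
\ref{shapiro} with $\fu$ in place of $\fn$, the whole supergroup of $\fu$ in
place of $N/N_{\bar0}$, and without $f$ and neutral fields. Now $\cA$ has
generators $b_\beta,\gamma^\beta$ for all roots $\beta$ of $\fu$. The spectral
sequence is multiplicative, and identifies the cohomology of
$V^k\otimes F\otimes\cA$ with the vertex algebra $V^k$. A vector $v$ is
represented by $v$ plus terms containing some $\partial^n\gamma^\beta$.

As in \ref{red}, this complex is the tensor product of two subcomplexes. The
first is generated by the $\varphi_\beta$ and their differentials, and has
cohomology $\CC$. The second is generated by $\cA$, the $\varphi^\beta$ and the
$J^a$, $a\in\fl\oplus\fu_-$. So $V^k$ embeds in the ghost number zero part of
the second one. The cocycle of the currents $J^a$, $a\in\fl$, is $k(.|.)$ plus
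half the difference of the Killing forms of $\fg$ and $\fl$ \cite[\S2]{KW}.
Setting $J^a=0$ for $a\in\fu_-$ and dividing by $I'$, we get a graded
homomorphism
$$\phi:V^k\to\cA\otimes\mathcal H\otimes V^{k'}(\fs)/I',$$
where $\mathcal H$ is the Heisenberg algebra of the center of $\fl$. Let $I$ be
its kernel.

Project the above representative of $a\in\fg$ to the second subcomplex. Modulo
terms containing $\gamma$ or $\partial\gamma$, we find that $\phi(a)$ is $0$ for
$a\in\fu_-$, is $a$ for $a\in\fl$, and is $\pm b_\beta$ for $a=e_\beta\in\fu$.
Zhu's $C_2$-algebra of the target has characters which are zero on the
$\gamma^\beta$ and on the center of $\fl$, arbitrary on the even $b_\beta$, and
given on $\fs$ by any point of $X(I')$. Composing them with $\phi$ gives
$X(I)\supset X(I')+(\fu_-)_{\bar0}$.

Suppose that $I=0$. In this paragraph characters are taken with respect to
energy, and $0<q<1$. Let $\cA'\subset\cA$ be spanned by the monomials without
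undifferentiated $\gamma$'s. Then $\cA'\otimes\mathcal H\otimes V^{k'}(\fs)$ has
the same character as $V^k$. By the $\ZZ$-grading, the image of a vector of
energy $n$ has degree at most $Cn$ in the undifferentiated $\gamma$'s, for some
constant $C$. Lemma \ref{A3}, applied to the PBW symbols of $I'$, therefore gives
$$\sum_n(Cn+1)^{-\dim\fu}\dim V^k_n\,q^n\le C'e^{-c/(1-q)}\ch V^k,\qquad c>0.$$
By Jensen's inequality the left side is at least
$(C\bar n+1)^{-\dim\fu}\ch V^k$, where
$\bar n=q\frac{d}{dq}\log\ch V^k=O((1-q)^{-2})$. This is a contradiction as
$q\to1$.
\end{proof}

\subsubsection{}\label{rule}
The principal nilpotent orbit of a Levi subalgebra induces the principal orbit,
and an orbit of codimension two in its nilpotent cone induces the subregular
one. In a simple Lie algebra the closure of the subregular orbit contains all
non-principal nilpotent elements. So \ref{crit} and \ref{levi} give two rules,
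valid when $I'\ne0$.
\begin{enumerate}
\item[(R1)] If $X(I')$ contains a principal nilpotent element of $\fs_{\bar0}$,
then $\cW^k(\fg,f)$ is not simple for any $f$.
\item[(R2)] Suppose that $X(I')$ contains a nilpotent element which is zero in
one ideal $\fsl_2\subset\fg^{(i)}$ of $\fs_{\bar0}$ and principal in the
remaining simple ideals, if any. Then $\cW^k(\fg,f)$ is not simple when $f_i$ is
not principal.
\end{enumerate}

\subsection{Four small algebras}\label{small}
We use only $\fs=\fsl_2$, $\osp(1,2)$, $\fsl(2,1)$ and $\osp(3,2)$. Let $\theta$
be the positive even root of $\fs$; for $\osp(3,2)$ take $\theta=2\delta$, and
let $\varepsilon$ be the positive root of $\fso_3$. The level
$k'_\theta=2k'/(\theta|\theta)$ equals $\kappa_\theta-2$, $\kappa_\theta-\frac32$,
$\kappa_\theta-1$, $\kappa_\theta-\frac12$ respectively. For $\osp(3,2)$ one has
$k'_\varepsilon=-4k'_\theta=\kappa_\varepsilon+2$. Note that $0\in X(I')$ always.

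\begin{stmt}{Lemma}
{\rm(i)} If $k'_\theta\notin\ZZ_{\ge0}$, then $f_\theta\in X(I')$.

{\rm(ii)} If $\fs=\osp(3,2)$ and $\kappa_\varepsilon\notin\ZZ$, then
$f_\theta+f_\varepsilon\in X(I')$.
\end{stmt}
\begin{proof}
Write $E_\alpha=e_\alpha t^{-1}$. (i) Otherwise $I'$ contains a non-zero vector
with the same $\fh$-weight and energy as some $E_\theta^n\vac$. Such vectors
form a line. Applying $(f_\theta t)^n$ gives a non-zero multiple of $\vac$, a
contradiction.

(ii) Otherwise $I'$ contains a vector
$v\notin\fm_{f_\theta+f_\varepsilon}V^{k'}(\fs)$ with the same $\fh$-weight and
energy as some $E_\theta^aE_\varepsilon^b\vac$. Put $\beta=\varepsilon+\delta$.
The kernel of $E_\beta$ on $V^{k'}(\fs)$ equals its image, which does not
contain $v$. So $E_\beta v\neq0$. For the principal grading this vector has
conformal weight $-\frac12$. The only creation operators of non-positive
conformal weight are $E_\theta,E_\varepsilon$, of weight $0$, and $E_\beta$, of
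weight $-\frac12$. Hence $E_\theta^aE_\varepsilon^bE_\beta\vac\in I'$. The
vector $E_\beta\vac$ is killed by $f_\theta t$ and $f_\varepsilon t$, and
neither $k'_\theta$ nor $k'_\varepsilon$ is an integer. Applying
$(f_\theta t)^a(f_\varepsilon t)^b$ we get $E_\beta\vac\in I'$, which forces
$k'=0$, a contradiction.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
Assume that (a), (b) and (c) all fail. Choose a positive ideal $\fg^{(i)}$ such
that $k_i\notin\ZZ$ or $f_i$ is not principal. In each case below, $I'\ne0$
follows from the criterion \ref{known} for $\fs$.

\subsubsection{$\fg$ is a Lie algebra}
Since (a) fails, $\kappa_\alpha=p/p'$ in lowest terms with $p\ge2$, for a short
root $\alpha$. Take for $\fs$ the corresponding $\fsl_2$. Rule (R2) applies if
$f$ is not principal, and (R1) applies if $p'\ge2$. In the remaining case
$\kappa_\alpha=p$ and $k_i\notin\ZZ$. Then $\kappa_{\theta_i}$ is $p/2$ or $p/3$
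in lowest terms, and (R1) applies to the $\fsl_2$ of a long root.

\subsubsection{$\fg^{(i)}=\fso_3\subset\osp(3,2n)$}
Take $\fs=\osp(3,2)$. If $k_i\notin\ZZ$, use \ref{small} (ii) and (R1).
Otherwise $f_i=0$. Since $k'_\theta<0$, we can use \ref{small} (i) and (R2).

\subsubsection{Other superalgebras with $\theta_i$ ordinary}
By the list of root systems, $\theta_i$ is the even root of a Levi factor
$\fs\cong\fsl(2,1)$. (For $\fsp_{2n}\subset\osp(2m,2n)$ this factor is
$\osp(2,2)$.) If $k_i\notin\ZZ$, use \ref{small} (i) and (R1). If $f_i$ is not
principal, use (R2).

\subsubsection{$\theta_i=2\delta$ for an odd root $\delta$}
Unless $2\kappa_{\theta_i}=1/p$ with $p$ an odd integer, we argue in the same
way with $\fs=\osp(1,2)$. This covers $\fg=\osp(1,2n)$, because (a) fails. So
let $2\kappa_{\theta_i}=1/p$ and $\fg=\osp(2m+1,2n)$ with $m\geq1$, or
$\fg=G(3)$. Then $\delta$ is a root of a Levi factor $\osp(3,2)$, for which
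$\kappa_\varepsilon=-2/p$. If $p\ge3$, use \ref{small} (ii) and (R1).

Let $p=1$. Then $k_i\in\ZZ$, so $f_i$ is not principal. If $\fg^{(i)}$ has rank
at least two, apply (R2) to a Levi factor $\fsl(2,1)$ whose even root is a short
root of $\fg^{(i)}$. Otherwise $f_i=0$ and $\kappa_\delta=2$. Since (c) fails,
the other component of $f$ is not principal. Hence $f$ lies in the closure of
the orbit induced from the zero orbit of $\osp(3,2)_{\bar0}$, and we conclude by
\ref{levi} and \ref{crit}.\qed

\section{Appendix}
Here we prove the three lemmas quoted above.

\subsection{}\label{A1}
\begin{stmt}{Lemma}
Let $\mathcal O$ be a $W$-orbit of non-isotropic roots and let $r\ge1$. The
expansion of $\sum_{\alpha\in\mathcal O}e^{-r\alpha}y^{-r}B_\alpha(y)$ at
$y=\infty$ contains no positive powers of $y$.
\end{stmt}
\begin{proof}
Let $\fg^{(i)}$ be the ideal whose roots have the same span as $\mathcal O$, let
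$\rho_i$ be its Weyl vector, and denote restriction to its Cartan subalgebra by
a bar. After multiplication by the Weyl denominator of $\fg^{(i)}$, the sum is
anti-invariant under the Weyl group of $\fg^{(i)}$. Let $S$ be the set of odd
roots $\beta$ with $\beta(\alpha^\vee)>0$. The term of $\alpha$ becomes
$$e^{-r\alpha}y^{-r}\sum_{\lambda\in W\rho_i}\pm e^\lambda y^{\lambda(\alpha^\vee)}
\prod_{\beta\in S}y^{-\beta(\alpha^\vee)/2}
\frac{1-e^{-\beta}}{1-y^{-\beta(\alpha^\vee)}e^{-\beta}}.$$
Its monomials $e^\mu y^j$ satisfy, for some $n_\beta\in\ZZ_{\ge0}$,
\begin{equation}\label{monom}
\mu=\lambda-r\alpha-\sum_{\beta\in S}n_\beta\beta,\qquad
j\le\lambda(\alpha^\vee)-r-\sum_{\beta\in S}\beta(\alpha^\vee)\,|n_\beta-\tfrac12|.
\end{equation}
It suffices to show that $\bar\mu$ is singular when $j>0$. As in
\cite[Appendix]{GK1}, we use that an integral weight shorter than $\rho_i$ is
singular.

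Suppose first that all $\bar\beta$, $\beta\in S$, are proportional to $\alpha$.
Since $n_\beta\le2|n_\beta-\frac12|$, we get
$|\mu(\alpha^\vee)|<\lambda(\alpha^\vee)$, so $|\bar\mu|<|\rho_i|$. This covers
Lie algebras, ideals of rank one, and the roots of $\osp(m,2n)$ proportional to
a coordinate vector.

In the other non-exceptional cases we may take
$\alpha=\varepsilon_1-\varepsilon_2$ in the standard coordinates of $\fg^{(i)}$.
Half of the $\bar\beta$ equal $\varepsilon_1$, and half equal $-\varepsilon_2$.
The sum of the $n_\beta$ over either half is at most
$\sum_S|n_\beta-\frac12|$. So both $\mu_1$ and $\mu_2$ lie strictly between
$\lambda_2$ and $\lambda_1$, while the other coordinates are those of $\lambda$.
In type $A$ two coordinates of $\bar\mu$ then coincide. In types $B,C,D$ the
number of coordinates of absolute value less than
$\max(|\lambda_1|,|\lambda_2|)$ is greater for $\bar\mu$ than for $\rho_i$. As
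all coordinates are congruent to those of $\rho_i$ modulo $\ZZ$, the weight
$\bar\mu$ is singular.

For the exceptional algebras, the pair
$\bigl(\max\lambda(\alpha^\vee),\frac12\sum_S\beta(\alpha^\vee)\bigr)$ is
$(3,2)$ and $(5,4)$ for the long and short roots of $G_2\subset G(3)$, and
$(4,2)$ and $(5,4)$ for the long and short roots of $B_3\subset F(4)$. So $j>0$
is possible only for a long root of $B_3$, say $\varepsilon_1+\varepsilon_2$,
with $r=1$, $\lambda_1+\lambda_2=4$ and all four $n_\beta\le1$. The $\bar\beta$
are $\frac12(\varepsilon_1+\varepsilon_2\pm\varepsilon_3)$, each taken twice.
Then all coordinates of $\bar\mu$ have absolute value at most $\frac32$, and
$|\bar\mu|^2\le\frac{27}4<\frac{35}4=|\rho_i|^2$.
\end{proof}

\subsection{}\label{A2}
Let $\fa$ be a semisimple Lie algebra with an $\fsl_2$-triple $e,2x,f$ such that
$\ad x$ has integer eigenvalues and $x$ is dominant. In this subsection roots
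and the Weyl group $W$ are those of $\fa$. Let $W_0$ be the stabilizer of $x$,
let $\Delta_0^+$ be the set of positive roots vanishing at $x$, and let $\pi_0$
be their product.

\begin{stmt}{Lemma}
For every $W_0$-invariant weight $\omega$ one has
$$\sum_{\alpha(x)>0}\omega(\alpha^\vee)\,s_\alpha\pi_0=2\omega(x)\,\pi_0 .$$
\end{stmt}
\begin{proof}
We use the polynomial representation of the graded Hecke algebra \cite{Lu}. The
operators $t_{s_i}=s_i+\alpha_i^{-1}(1-s_i)$ define an action $w\mapsto t_w$ of
$W$ on polynomials, which agrees with the usual one on leading terms. For the
longest element $w_0$ one has
\begin{equation}\label{hecke}
t_{w_0}\,\omega=w_0(\omega)\,t_{w_0}+\sum_{\alpha>0}\omega(\alpha^\vee)\,t_{w_0}t_{s_\alpha}.
\end{equation}
A rank one computation shows that the $t_{s_i}$ are self-adjoint for the pairing
$$\langle p,p'\rangle=\Bigl[\sum_{w\in W}w\Bigl(pp'\prod_{\alpha>0}\frac{\alpha+1}{\alpha}\Bigr)\Bigr](x);$$
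the expression in brackets is a polynomial. Put
$v=\prod_{\beta\in\Delta_0^+}(\beta-1)$. Up to a scalar, $v$ is the only
polynomial of degree at most $|\Delta^+_0|$ on which the $t_w$, $w\in W_0$, act
by the sign character. Since $w_0x=-x$, the element $w_0$ normalizes $W_0$, so
$t_{w_0}v=\pm v$.

Let $\Alt=\sum_{w\in W_0}\mathrm{sgn}(w)w$. We claim that, for some $c\ne0$,
\begin{equation}\label{loc}
\langle v,p\rangle=c\,(\Alt p/\pi_0)(x)\quad\text{for all }p.
\end{equation}
The terms with $w\in W_0$ give exactly the right side. To see that the others
give zero, let $G\supset P\supset B$ be the adjoint group, the parabolic
subgroup of $\fa_{\geq0}$ and the Borel subgroup. Consider the proper map
$\mu:G\times_B\fa_{>0}\to\fa$, with $\CC^*$ acting by dilations. The polynomial
$v\prod_{\alpha>0}(\alpha+1)$ is, up to sign, the equivariant Euler class of
$\fa/\fa_{>0}$ with dilation parameter $-1$. By the localization formula,
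$\pm\langle v,p\rangle$ is the equivariant direct image $\mu_*p$, restricted to
the one-parameter subgroup generated by $(x,-1)$. This subgroup fixes $e$, so we
may restrict $\mu_*p$ further to the point $e$. The components of the fixed
locus in $G\times_B\fa_{>0}$ are indexed by $W_0\backslash W$. As $P$ is the
Jacobson--Morozov parabolic of the even nilpotent $e$, one has
$\mu^{-1}(e)=P/B$. So the images of the components with non-trivial index miss
$e$, and they contribute zero. This proves \eqref{loc}.

By \eqref{loc}, $\langle v,v\rangle\ne0$ and
$\langle v,\omega v\rangle=\omega(x)\langle v,v\rangle=-\langle v,w_0(\omega)v\rangle$.
Apply \eqref{hecke} to $v$ and pair with $v$. We get
$$2\omega(x)\langle v,v\rangle=\sum_{\alpha>0}\omega(\alpha^\vee)\langle v,t_{s_\alpha}v\rangle.$$
The operator $\Alt$ kills polynomials of degree less than $|\Delta_0^+|$. So, by
\eqref{loc}, the two sides of the required identity have the same image under
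$\Alt$. Both are $W_0$-anti-invariant, hence they are equal.
\end{proof}

\subsection{}\label{A3}
\begin{stmt}{Lemma}
Let $S$ be the free supercommutative differential algebra on finitely many
generators of energy one. Let $J\ne0$ be a differential ideal, homogeneous in
energy and in polynomial degree. Then there are $C,c>0$ such that
$\ch(S/J)\le Ce^{-c/(1-q)}\ch S$ for $0<q<1$.
\end{stmt}
\begin{proof}
The variables of $S$ are $a(n)=\partial^{n-1}a/(n-1)!$, where $a$ is a generator
and $n\ge1$. Take a non-zero $g\in J$ of degree $r\geq1$ and energy $w$. View
$\sum_j\partial^jg/j!$ as a supersymmetric tensor. Its coefficient at
$a_1(n_1)\otimes\dots\otimes a_r(n_r)$ is a polynomial in $n_1,\dots,n_r$ of
degree less than $w$, and it is non-zero for some generators $a_1,\dots,a_r$.
Hence, for each $m\ge1$, some $\partial^jg$ contains a monomial with all
$n_i\in[m,m+w]$.

Choose a multiplicative order in which monomials with smaller $\sum n_i^2$ lead.
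The leading monomial $M_m$ of this $\partial^jg$ then satisfies
$\sum(n_i-m)^2\le rw^2$. Let $m$ run through the positive multiples of a large
integer. The $M_m$ then involve disjoint sets of variables, with $n_i\le2m$. The
quotient $S/J$ is spanned by the monomials divisible by none of them. Therefore
$$\ch(S/J)\le\ch S\cdot\prod_m\bigl(1-(q^{2m}/2)^r\bigr)
\le\ch S\cdot\exp\Bigl(-2^{-r}\sum_mq^{2rm}\Bigr),$$
and the assertion follows.
\end{proof}

\end{document}
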